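\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=22cm,width=16.5cm,hmarginratio={1:1}]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{manualtheoreminner}{Theorem}
\newenvironment{manualtheorem}[1]{%
  \renewcommand\themanualtheoreminner{#1}\manualtheoreminner}{\endmanualtheoreminner}
\newtheorem{dummy}{}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\pd}{\partial}
\newcommand{\bT}{\mathbf T}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\res}{res}
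\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Growth of higher Painlev\'e transcendents]
{String equation, Sato Grassmannian, and the growth of higher Painlev\'e transcendents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining the polynomial reduction of the KP hierarchy with the string equation, we determine how fast higher Painlev\'e transcendents grow.
For coprime $p,q\geq2$, every solution of the string equation $[P,Q]=\hbar$ of type $(p,q)$ is shown to be meromorphic of order exactly $2(p+q)/(p+q-1)$, with matching upper and lower bounds for the number of its poles in every large disc.
The case $p=2$ proves Shimomura's conjecture on the first Painlev\'e hierarchy.
The upper bound also extends to the second Painlev\'e hierarchy, and it shows that the tau-function of any local holomorphic solution of the KdV equation has order at most three.
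\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

String equations are one of the main sources of new transcendental functions in mathematical physics.
In the form due to Douglas~\cite{Dou90}, the string equation of type $(p,q)$ is the relation $[P,Q]=\hbar$ between two ordinary differential operators of coprime orders $p$ and $q$. It governs the $(p,q)$ minimal model of two-dimensional gravity.
The case $q=1$ leads to the generalized Kontsevich model.
The case $(2,3)$ is the first Painlev\'e equation, and the case $(2,2\nu+1)$ is the equation of order $2\nu$ in the first Painlev\'e hierarchy.
These equations describe isomonodromic deformations~\cite{Moo90}, which explains why their solutions are meromorphic~\cite{Miw81} (see~\cite{DSS20} for a proof for the first and second Painlev\'e hierarchies).
The next basic question is their order of growth.

For the classical Painlev\'e equations this question goes back to Boutroux~\cite{Bou13}.
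It was answered by Shimomura~\cite{Shi03} and Steinmetz~\cite{Ste02}, who proved that the first, second and fourth transcendents have order at most $5/2$, $3$ and $4$ (see also~\cite{GLS02}).
For the first equation the value $5/2$ is exact, by an estimate of Mues and Redheffer~\cite{MR74}.
For the equation of order $2\nu$ in the first hierarchy, Shimomura~\cite{Shi04} proved that every meromorphic solution has order at least $(2\nu+3)/(\nu+1)$, and he conjectured that equality holds.
In a related direction, Domrin~\cite{Dom10,Dom21} proved that every local holomorphic solution of the KdV equation has a tau-function which is entire in $x$, and discussed its possible order of growth.

To the best of our knowledge, no finite upper bound for the order has been proved for general solutions of the higher members of either Painlev\'e hierarchy.
Our approach comes from the recent work of Guo, Ji, Yang and Zhang~\cite{GJYZ26}.
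Following~\cite{KS91,Sch91}, they use the fact that a polynomial reduction and a string equation pin down a point of the Sato Grassmannian, and hence its affine coordinates and its tau-function. In this way they identify the generalized Kontsevich model with topological recursion and with $r$-spin theory.
We make this uniqueness quantitative.
The recursion which determines the point also bounds its affine coordinates, and the Schur expansion turns these bounds into a sharp estimate for the tau-function.

\subsection{Main results}
Let $\pd=d/dx$ and $p\geq2$. We consider an operator
\[
P=\pd^p+u_2(x)\pd^{p-2}+\cdots+u_p(x)
\]
with coefficients holomorphic near $x=0$.
It has a KP tau-function $\tau(\bT)$, a formal power series in $\bT=(T_1,T_2,\dots)$ (see \S\ref{sec:KP}).
The restriction $\tau(x):=\tau(x,0,0,\dots)$ satisfies $u_2=p\,\pd^2\log\tau(x)$.
We write $\cT(r,f)$ for the Nevanlinna characteristic of a meromorphic function $f$, so that the order of $f$ is $\limsup_{r\to\infty}\log\cT(r,f)/\log r$.

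Let $s\geq2$ be an integer coprime to $p$. We consider two conditions on $P$.
\begin{enumerate}
\item[(A)] There are a monic differential operator $Q$ of order $q$, with coefficients holomorphic near $0$, and a nonzero polynomial $f$ such that
\[
[P,Q]=f(P),\qquad s=p+q-p\deg f .
\]
\item[(B)] The operator $P$ is the value at $t=0$ of a solution of $\pd_tP=[B,P]$, where $B$ is a monic differential operator of order $s$, and all coefficients are holomorphic near $(x,t)=(0,0)$.
\end{enumerate}

Our first result is a general upper bound.

\begin{manualtheorem}{1}[=Theorem~\ref{thm:upper}]\label{thm:main1}
Assume {\rm(A)} or {\rm(B)}. Then $\tau(T_1,\dots,T_{s-1},0,\dots)$ is an entire function, and for some constant $C$,
\[
\log|\tau(T_1,\dots,T_{s-1},0,\dots)|\leq C\Big(1+\sum_{j=1}^{s-1}|T_j|^{\frac{2s}{s-j}}\Big).
\]
Every $u_i$ extends to a meromorphic function on $\C$, and $\cT(r,u_i)=O\big(r^{2s/(s-1)}\big)$.
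\end{manualtheorem}

Our second result says that for the Douglas equation this bound is attained by every solution.

\begin{manualtheorem}{2}[=Theorem~\ref{thm:exact}]\label{thm:main2}
Let $p,q\geq2$ be coprime, and let $P$ satisfy {\rm(A)} with $f$ a nonzero constant.
Let $n(r)$ be the number of distinct poles of $u_2$ in $|x|\leq r$.
Then, as $r\to\infty$,
\[
n(r)\ \asymp\ \cT(r,u_2)\ \asymp\ \log\max_{|x|=r}|\tau(x)|\ \asymp\ r^{\rho},
\qquad \rho=\frac{2(p+q)}{p+q-1}.
\]
\end{manualtheorem}

Here $\asymp$ means that the ratio stays between two positive constants for all large $r$.
The exponent equals $2-\gamma_{\rm str}$, where $\gamma_{\rm str}=-2/(p+q-1)$ is the string susceptibility of the model~\cite{DGZ95}.
Thus the scaling exponent of the genus zero free energy is the exact order of every analytic solution.

\begin{corollary}[=Corollary~\ref{cor:PI}]
Shimomura's conjecture is true. Every solution of the equation of order $2\nu$ in the first Painlev\'e hierarchy has order exactly $(2\nu+3)/(\nu+1)$.
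\end{corollary}

Our third result collects two further consequences of Theorem~\ref{thm:main1}.

\begin{manualtheorem}{3}[=Theorem~\ref{thm:PII}+Theorem~\ref{thm:KdV}]
Every solution of the equation of order $2\nu$ in the second Painlev\'e hierarchy has order at most $(2\nu+1)/\nu$.
Every local holomorphic solution of the KdV equation has, at each time, a tau-function of order at most $3$ in $x$, and this bound is optimal.
\end{manualtheorem}

Two ingredients of the proofs have earlier sources.
The idea that a holomorphic flow forces Gevrey bounds on formal scattering data, and that such bounds give an entire tau-function, is due to Domrin~\cite{Dom10,Dom21}.
Rescaling arguments have been used for the classical transcendents by Steinmetz~\cite{Ste17}.
What is new here is the sharp estimate of the tau-function, its uniformity in the base point, and the use of this uniformity to count poles from below.

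\subsection{Outline of the paper}
Section~\ref{sec:KP} fixes the notation for Sato's theory.
In \S\ref{sec:string} we rewrite the string equation as a Riccati equation and bound the affine coordinates.
Theorems~\ref{thm:main1} and~\ref{thm:main2} are proved in \S\ref{sec:growth} and \S\ref{sec:poles}.
The applications to the Painlev\'e hierarchies and to the KdV equation are given in \S\ref{sec:Painleve}.

\section{Review of the KP hierarchy and the polynomial reduction}\label{sec:KP}
This section contains the standard facts that we use. They can be found in~\cite{Dic03,Sat81,SW85}.

\subsection{Wave function and affine coordinates}
Give $u_i^{(n)}$ the weight $i+n$, and put $L=P^{1/p}=\pd+O(\pd^{-1})$.
The coefficient of $\pd^{-i}$ in $L^k$ is a differential polynomial in $u=(u_2,\dots,u_p)$, homogeneous of weight $k+i$.
When all derivatives of $u$ are set to zero, it becomes the coefficient of $\xi^{-i}$ in $(\xi^p+\sum_ju_j\xi^{p-j})^{k/p}$.
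In particular, if $\res$ denotes the coefficient of $\pd^{-1}$, then for $1\leq j\leq p-1$,
\begin{equation}\label{eq:triangular}
\res L^j=\tfrac jp\,u_{j+1}+(\text{a differential polynomial in }u_2,\dots,u_j).
\end{equation}

There is a unique dressing operator $K=1+O(\pd^{-1})$ with $L=K\pd K^{-1}$ whose wave function $\psi(x,z)=Ke^{xz}$ satisfies $\psi(0,z)=1$.
We have $P\psi=z^p\psi$.
Any solution of $P\phi=z^p\phi$ of the form $\phi=e^{xz}\sum_{i\geq i_0}\phi_i(x)z^{-i}$ has a constant leading coefficient. By induction, it is the product of $\psi$ and an element of $\C(\!(z^{-1})\!)$.

The point of the Sato Grassmannian attached to $P$ is
\[
W=\operatorname{span}_{\C}\{\pd^n\psi(0,z):n\geq0\}\subset\C(\!(z^{-1})\!).
\]
It has a unique basis of the form $z^k+\sum_{l\geq0}b_{k,l}z^{-l-1}$, $k\geq0$.
The numbers $b_{k,l}$ are its affine coordinates.

\subsection{Tau-function and Schur expansion}
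Write a partition in Frobenius notation as $\mu=(k_1,\dots,k_d\,|\,l_1,\dots,l_d)$. Then $|\mu|=\sum_i(k_i+l_i+1)\geq d^2$.
The tau-function of $W$ is (see also~\cite[\S1]{GJYZ26})
\begin{equation}\label{eq:Schur}
\tau(\bT)=\sum_\mu C_\mu S_\mu(\bT),\qquad
C_\mu=(-1)^{d+\sum_il_i}\det\big(b_{k_i,l_j}\big)_{i,j=1}^d ,
\end{equation}
and $\tau(\mathbf 0)=1$. The Schur polynomials are given by Giambelli's formula~\cite[\S I.3]{Mac95}:
\begin{equation}\label{eq:Giambelli}
S_\mu=\det\big(S_{(k_i|l_j)}\big)_{i,j=1}^d,\qquad
S_{(k|l)}=\sum_{i=0}^{l}(-1)^ih_{k+1+i}\,e_{l-i},
\end{equation}
where $\sum_nh_nz^n=\exp(\sum_jT_jz^j)$ and $\sum_ne_n(-z)^n=\exp(-\sum_jT_jz^j)$.

Put $\pd_j=\pd/\pd T_j$ and $\be=(1,0,0,\dots)$. We need two properties of $\tau$ along the line $\bT=x\be$.
\begin{enumerate}
\item[(T1)] The series $H_j(x):=(\pd_j\log\tau)(x\be)$ satisfies $H_j'=\res L^j$.
\item[(T2)] Every partial derivative of $\log\tau$ of order at least two, restricted to this line, is a universal differential polynomial in $u$.
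\end{enumerate}

\subsection{Polynomial reduction}\label{sec:reduction}
Since $P\psi=z^p\psi$, we have $z^pW\subset W$. Define
\[
y_\alpha(z)=z^{-\alpha}\pd^\alpha\psi(0,z)=1+O(z^{-1}),\qquad 0\leq\alpha\leq p-1 .
\]
Then $y_0=1$, and the series $z^{pn+\alpha}y_\alpha$, $n\geq0$, form a basis of $W$.
So $W$ is determined by the vector $y=(y_0,\dots,y_{p-1})$.

Let $B$ be a monic differential operator of order $n$, and give the weight $i$ to its coefficient of $\pd^{n-i}$.
Division by $P$ yields $\pd^\alpha B=\sum_{0\leq\beta<p,\,k\geq0}c_{\beta k}(x)\pd^\beta P^k$, where $c_{\beta k}$ has weight $\alpha+n-\beta-pk$.
Applying this to $\psi$, we get
\begin{equation}\label{eq:MB}
\big(z^{-\alpha}\pd^\alpha B\psi|_{x=0}\big)_\alpha=\sM_B\,y,\qquad
\sM_B=z^n\Big(\Pi^n+\sum_{j\geq1}\sM_jz^{-j}\Big).
\end{equation}
Here $\Pi$ is the cyclic shift $(\Pi v)_\alpha=v_{\alpha+1\bmod p}$, and the sum is finite.
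The entries of $\sM_j$ are the values at $0$ of universal differential polynomials of weight $j$ in the coefficients of $P$ and $B$.
If $n$ is coprime to $p$, then $1$ is a simple eigenvalue of $\Pi^n$, with eigenvector $\one=(1,\dots,1)$.

\section{String equation and affine coordinates}\label{sec:string}
In this section we show that either of the conditions (A) and (B) gives a Riccati equation for $y$. We then use this equation to estimate the affine coordinates.

\subsection{String equation and its Riccati version}
For a $p\times p$ matrix $E$ and a vector $y$ with $y_0=1$, put
\[
F(E,y)=(\Pi^n+E)y-\big((\Pi^n+E)y\big)_0\,y ,
\]
where $n=q$ in case (A) and $n=s$ in case (B). In both cases $n$ is coprime to $p$.
The component of index $0$ of $F$ vanishes.

\begin{proposition}\label{prop:Riccati}
Assume {\rm(A)} or {\rm(B)}.
There is a formal series $y(t,z)=\one+O(z^{-1})$ with coefficients holomorphic near $t=0$, such that $y_0(t,z)=1$, $y(0,z)=y(z)$, and
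\begin{equation}\label{eq:Riccati}
\pd_ty=c(t)\,z^s\,F\big(E(t,z),y\big).
\end{equation}
Here $c$ is holomorphic near $0$ with $c(0)\neq0$, and $E$ is holomorphic near $(t,z)=(0,\infty)$ with $E(t,\infty)=0$.
\end{proposition}

\begin{proof}
In case (B), construct $\psi$ and $y$ for each value of $t$.
The operator $\pd_t-B$ commutes with $P$, so $(\pd_t-B)\psi=-\gamma(t,z)\psi$ for a scalar series $\gamma$.
Apply $z^{-\alpha}\pd^\alpha$ and set $x=0$. This gives $\pd_ty=\sM_By-\gamma y$, and $y_0=1$ forces $\gamma=(\sM_By)_0$.
Thus \eqref{eq:Riccati} holds with $c=1$ and $E=z^{-s}\sM_B-\Pi^s$.

In case (A), put $\lambda=z^p$. We have
\[
(P-\lambda)Q\psi=f(\lambda)\psi,\qquad (P-\lambda)\pd_\lambda\psi=\psi .
\]
Hence $Q\psi=\big(f(\lambda)\pd_\lambda+\gamma(z)\big)\psi$ for a scalar series $\gamma$. In other words, $f(\lambda)\pd_\lambda+\gamma$ is a Kac--Schwarz operator of $W$.
Applying $z^{-\alpha}\pd^\alpha$ at $x=0$ as before, we find
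\[
z\pd_zy=Ay-(Ay)_0\,y,\qquad A(z)=\frac{pz^p}{f(z^p)}\,\sM_Q-\diag(0,1,\dots,p-1).
\]
Let $f_*$ be the leading coefficient of $f$. Then $A=(p/f_*)z^s\big(\Pi^q+E(z)\big)$, with $E$ holomorphic and vanishing at $\infty$.
Now take $y(t,z)=y(e^tz)$, $E(t,z)=E(e^tz)$ and $c(t)=pe^{st}/f_*$.
\end{proof}

\begin{example}
Let $u''+3u^2=x$, $P=\pd^2+u$ and $Q=\pd^3+\frac32u\pd+\frac34u'$. Then $[P,Q]=-\frac14$ and $s=5$.
The series $\chi=zy_1(z)$ satisfies
\[
-\frac1{8z}\frac{d\chi}{dz}=z^4-\frac u2z^2+\frac{u^2}4+\frac{u'}2\chi-\Big(z^2+\frac u2\Big)\chi^2,
\]
where $u$ and $u'$ are evaluated at $x=0$.
\end{example}

\subsection{Estimate of the affine coordinates}
For $\Lambda\geq1$ and real $m>0$ we put
\[
\theta_m=\max\big(\Lambda,\,m^{1/s}\big).
\]
The first half of the next proof is a form of the Gevrey estimate for singularly perturbed equations~\cite{CRSS00}. We give it in full because the dependence on $\Lambda$ is essential in \S\ref{sec:poles}.
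Vectors carry the maximum norm, and matrices the associated operator norm.

\begin{proposition}\label{prop:affine}
Suppose that in \eqref{eq:Riccati} the functions $c$ and $E$ are holomorphic for $|t|<t_0$ and $\Lambda\leq|z|\leq\infty$, and that $|c|\geq c_0>0$ and $\|E\|\leq\Lambda/|z|$ there. Then
\begin{equation}\label{eq:affine}
|b_{k,l}|\leq(C_0\theta_m)^m,\qquad m=k+l+1,
\end{equation}
where $C_0\geq1$ depends only on $p,n,s,t_0,c_0$.
\end{proposition}

\begin{proof}
Write $y=\one+v$ with $v_0=0$, and put $\varepsilon=1/(2p)$.
We have $F(0,\one)=0$. The derivative of $F(0,\one+v)$ at $v=0$ is the map induced by $\Pi^n-1$ on $\C^p/\C\one$, and this map is invertible.
By the implicit function theorem there is $\varepsilon'>0$ such that the equation $F(E,\one+v)=w$ has a holomorphic solution $v=\Phi(E,w)$ for $\|E\|,\|w\|\leq\varepsilon'$, with $\Phi(0,0)=0$ and $\|\Phi\|\leq\varepsilon$.
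As an identity of formal series, \eqref{eq:Riccati} becomes
\[
v=\Phi\big(E,\;c^{-1}z^{-s}\pd_tv\big).
\]

Fix $m\geq1$ and put $R=C_0\theta_m$. Define
\[
v^0=0,\qquad v^{i+1}=\Phi\big(E,\;c^{-1}z^{-s}\pd_tv^i\big),\qquad 0\leq i<m .
\]
We claim that $v^i$ is holomorphic and bounded by $\varepsilon$ for $|t|<t_0(1-\frac i{m+1})$ and $R\leq|z|\leq\infty$.
If this holds for $i$, then Cauchy's inequality gives $\|\pd_tv^i\|\leq(m+1)\varepsilon/t_0$ on the next smaller disc.
Since $R\geq C_0\Lambda$ and $R^s\geq C_0^sm$, both arguments of $\Phi$ are bounded by $\varepsilon'$ once $C_0$ is large in terms of $\varepsilon',t_0,c_0$. This proves the claim.
Each iteration improves the agreement with $v$ by a factor $z^{-s}$.
Therefore $\tilde y(z)=\one+v^m(0,z)$ satisfies
\[
\tilde y-y=O(z^{-m-1}),\qquad \|\tilde y(z)-\one\|\leq\varepsilon\quad\text{for }|z|\geq R .
\]

Now let $k+l+1=m$. Define a linear map $J$ on $\C[z]$ by $Jz^{pi+\alpha}=z^{pi+\alpha}\tilde y_\alpha$, and let $\pi_+$ and $\pi_-$ be the projections onto the nonnegative and the negative powers of $z$.
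The map $\pi_+J$ is unitriangular, so there is a unique polynom.ial $g$, of degree $k$, with $\pi_+Jg=z^k$.
The coefficient of $z^{-l-1}$ in $Jg$ depends on $\tilde y$ only modulo $z^{-m-1}$. By \S\ref{sec:reduction}, it therefore equals $b_{k,l}$.

In the normalized $L^2$-norm on the circle $|z|=R$ we have $\|(J-1)g\|\leq p\varepsilon\|g\|=\frac12\|g\|$.
From $z^k=g+\pi_+(J-1)g$ we get $\|g\|\leq2R^k$, and then $\|\pi_-Jg\|=\|\pi_-(J-1)g\|\leq R^k$.
Hence $|b_{k,l}|R^{-l-1}\leq R^k$, which is \eqref{eq:affine}.
\end{proof}

\section{Growth of the tau-function}\label{sec:growth}
In this section we sum the Schur expansion and prove Theorem~\ref{thm:main1}.

\subsection{Estimate of the Schur expansion}
For $N>0$ consider the polydisc
\[
\D_\Lambda(N)=\big\{\bT:\ |T_j|\leq N\Lambda^{-j}\ \text{ for }j<s,\quad T_j=0\ \text{ for }j\geq s\big\}.
\]

\begin{proposition}\label{prop:tau}
Suppose that \eqref{eq:affine} holds, and let $1\leq N\leq\Lambda^s$.
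Then the series \eqref{eq:Schur}, and its termwise derivative with respect to any $T_j$ with $j\geq1$, converge uniformly on $\D_\Lambda(N)$. On this polydisc,
\[
|\tau|\leq e^{CN^2},\qquad |\pd_j\tau|\leq C'_j\Lambda^je^{CN^2},
\]
where $C$ depends only on $s$ and $C_0$, and $C_j'$ only on $s$, $C_0$ and $j$.
\end{proposition}

\begin{proof}
We first bound the hook Schur polynomials. Let $m=k+l+1$, $C_1=e^7C_0$, $R=C_1\theta_m$ and $\Xi=\sum_j|T_j|R^j$.
Cauchy's inequality gives $|h_i|,|e_i|\leq R^{-i}e^{\Xi}$, so \eqref{eq:Giambelli} gives
\[
|S_{(k|l)}|\leq mR^{-m}e^{2\Xi}.
\]
On $\D_\Lambda(N)$ we have $\Xi\leq(s-1)C_1^{s-1}N(\theta_m/\Lambda)^{s-1}$. Since $\Lambda\geq N^{1/s}$,
\[
N(\theta_m/\Lambda)^{s-1}\leq N+N^{1/s}m^{1-1/s}.
\]
By Young's inequality, $2\Xi\leq C_2N+m$ for a constant $C_2$ depending only on $s$ and $C_0$.

Next we separate the indices $k$ and $l$. Put $\omega_k=(\theta_{k+1/2})^{k+1/2}$.
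For $0<a\leq m$ we have $\theta_a\leq\theta_m\leq(m/a)\theta_a$ and $(m/a)^a\leq e^{m-a}$.
Using this for $a=k+\frac12$ and $a=l+\frac12$, we obtain $\omega_k\omega_l\leq\theta_m^m\leq e^m\omega_k\omega_l$. Consequently,
\[
|b_{k,l}|\leq(eC_0)^m\,\omega_k\omega_l,\qquad
|S_{(k|l)}|\leq e^{C_2N}\Big(\frac{e^2}{C_1}\Big)^m\frac1{\omega_k\omega_l}.
\]
Expand the two determinants in \eqref{eq:Schur} and \eqref{eq:Giambelli}.
In each term of either determinant the values of $m$ add up to $|\mu|$, and the factors $\omega$ cancel between the two. So
\[
|C_\mu S_\mu|\leq(d!)^2\,e^{dC_2N}\,e^{-4|\mu|}.
\]
Now $(d!)^2\leq e^{d^2}$, $dC_2N\leq\frac14C_2^2N^2+d^2$ and $d^2\leq|\mu|$. Hence
\[
|C_\mu S_\mu|\leq e^{C_2^2N^2/4}\,e^{-2|\mu|}.
\]
There are at most $2^n$ partitions of $n$, so the series converges uniformly and the first estimate follows.

Finally, $\pd_jh_i=h_{i-j}$ and $\pd_je_i=\pm e_{i-j}$. So differentiating one hook multiplies its bound by at most $2R^j$, and $R\leq C_1\Lambda|\mu|$ for every hook that occurs in $S_\mu$.
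By the Leibniz rule, the bound for $C_\mu\,\pd_jS_\mu$ is at most $2|\mu|(C_1\Lambda|\mu|)^j$ times the bound for $C_\mu S_\mu$. The second estimate follows.
\end{proof}

\subsection{The upper bound}
\begin{theorem}[=Theorem~\ref{thm:main1}]\label{thm:upper}
Assume {\rm(A)} or {\rm(B)}. Then $\tau(T_1,\dots,T_{s-1},0,\dots)$ is entire, and
\[
\log|\tau(T_1,\dots,T_{s-1},0,\dots)|\leq C\Big(1+\sum_{j=1}^{s-1}|T_j|^{\frac{2s}{s-j}}\Big).
\]
Every $u_i$ is meromorphic on $\C$, has poles only at the zeros of $\tau(x)$, and satisfies $\cT(r,u_i)=O(r^{2s/(s-1)})$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:Riccati}, the hypotheses of Proposition~\ref{prop:affine} hold for some $t_0,c_0$ and some $\Lambda=\Lambda_0$.
Then \eqref{eq:affine} holds, with the same $C_0$, for every $\Lambda\geq\Lambda_0$.
Apply Proposition~\ref{prop:tau} with $N=\Lambda^s$. The polydiscs $\{|T_j|\leq\Lambda^{s-j}\}$ exhaust $\C^{s-1}$, and $\log|\tau|\leq C\Lambda^{2s}$ on them.
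Choosing $\Lambda$ to be the largest of $\Lambda_0$ and the numbers $|T_j|^{1/(s-j)}$ gives the first assertion.

Put $\rho=2s/(s-1)$, and let $\mathcal E$ be the ring of entire functions $g$ with $\log^+\max_{|x|=r}|g|=O(r^\rho)$. It is closed under differentiation.
The same argument shows that $\tau(x)$ and all the functions $(\pd_j\tau)(x\be)$ belong to $\mathcal E$.
By (T1) and \eqref{eq:triangular}, each $u_i$ is a differential polynomial in $H_1,\dots,H_{p-1}$. Therefore $u_i\in\mathcal E[1/\tau(x)]$.
A quotient of two elements of $\mathcal E$ has characteristic $O(r^\rho)$, which completes the proof.
\end{proof}

\section{Poles of the solutions of the string equation}\label{sec:poles}
In this section we prove Theorem~\ref{thm:main2}. We assume that
\[
[P,Q]=\hbar\neq0,\qquad p,q\geq2\ \text{ coprime},\qquad s=p+q,\qquad \rho=\frac{2s}{s-1}.
\]
Let $Z$ be the set of zeros of $\tau(x)$. Since $u_2=p\,\pd^2\log\tau$, it is exactly the set of poles of $u_2$.
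Let $\delta(x)\in[0,\infty]$ be the distance from $x$ to $Z$.
Constants may depend on the solution, but never on the radius $r$.

The plan is the following. If there were few poles, then the rescaled solution would converge to a solution of the dispersionless string equation which is holomorphic near the origin. We show that no such solution exists.

\subsection{Integrated form of the string equation}
Since $[\pd^p,x\pd^{1-p}]=p$, the operator $K^{-1}QK-\frac\hbar px\pd^{1-p}$ commutes with $\pd^p$. So it has constant coefficients.
Conjugating back, we find constants $g_k$ with $g_q=1$ such that
\begin{equation}\label{eq:Q}
Q=\sum_{k=1-p}^{q}g_kL^k+\frac\hbar p\,x\,\pd^{1-p}+O(\pd^{-p}).
\end{equation}
In particular, the coefficient of $\pd^{q-i}$ in $Q$ is a differential polynomial in $u$ whose terms have weight at most $i$.

Let $F_i[u]$ be the coefficient of $\pd^{-i}$ in $L^q$. It has weight $q+i$.
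The negative powers of $\pd$ in \eqref{eq:Q} give, for $1\leq i\leq p-1$,
\begin{equation}\label{eq:integrated}
F_i[u]+(\text{terms of lower weight})+\delta_{i,p-1}\,\frac\hbar p\,x=0 ,
\end{equation}
where $\delta_{i,p-1}$ is the Kronecker symbol. These identities hold on $\C\setminus Z$ by analytic continuation.
Let $F_i^0(u_2,\dots,u_p)$ be the polynomial obtained from $F_i$ by setting all derivatives to zero.

\begin{lemma}\label{lem:nondegenerate}
The only common zero of $F_1^0,\dots,F_{p-1}^0$ in $\C^{p-1}$ is the origin.
\end{lemma}

\begin{proof}
Let $U$ be a common zero, let $\hat P=\xi^p+\sum_iU_i\xi^{p-i}$, and let $\hat Q$ be the polynomial part of $\hat P^{q/p}$.
Then $\hat Q=\hat P^{q/p}+O(\xi^{-p})$. Hence the polynomial $p\hat P\hat Q'-q\hat P'\hat Q$ is $O(\xi^{-1})$, so it vanishes, and $\hat Q^p=\hat P^q$.
Since $p$ and $q$ are coprime, every root of $\hat P$ has multiplicity divisible by $p$.
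Thus $\hat P=(\xi-\xi_0)^p$, and $\xi_0=0$ because $\hat P$ has no term $\xi^{p-1}$.
\end{proof}

\subsection{A priori estimate away from the poles}
The next lemma uses the rescaling argument of Zalcman~\cite{Zal75}, in the form familiar from~\cite{PQS07}.

\begin{lemma}\label{lem:apriori}
Put $\sigma(x)=\max_i|u_i(x)|^{1/i}$. There is a constant $C$ such that
\begin{equation}\label{eq:apriori}
\sigma(x)\leq C\big(1+|x|^{1/(s-1)}+\delta(x)^{-1}\big),\qquad x\notin Z .
\end{equation}
Consequently, let $r\geq1$, $\Lambda=r^{1/(s-1)}$ and $\frac12\leq M\leq r\Lambda$. If $|x|\leq r$ and $\delta(x)\geq M/\Lambda$, then
\begin{equation}\label{eq:jets}
|u_i^{(n)}(x)|\leq C_nM^{-n}\Lambda^{i+n},\qquad n\geq0 ,
\end{equation}
with $C_n$ independent of $x$, $r$ and $M$.
\end{lemma}

\begin{proof}
Suppose that $\sigma$, divided by the bracket in \eqref{eq:apriori}, tends to infinity along a sequence $x_m$.
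Put $R_m=\frac12\min(\delta(x_m),1+|x_m|)$. Then $R_m\sigma(x_m)\to\infty$.
Let $a_m$ maximize $(R_m-|x-x_m|)\sigma(x)$ on the disc $|x-x_m|\leq R_m$. Put $\sigma_m=\sigma(a_m)$ and $R_m'=R_m-|a_m-x_m|$.
Then $\sigma_m\geq\sigma(x_m)$ and $R_m'\sigma_m\to\infty$. Moreover, $\sigma\leq2\sigma_m$ on the disc $|x-a_m|\leq R_m'/2$.

The functions $\sigma_m^{-i}u_i(a_m+\zeta/\sigma_m)$ are thus bounded by $2^i$ on discs which exhaust the $\zeta$-plane.
By the theorems of Montel and Liouville, a subsequence converges locally uniformly to constants $U_i$, and $\max_i|U_i|^{1/i}=1$.
Divide \eqref{eq:integrated} at $x=a_m$ by $\sigma_m^{q+i}$.
Since $\sigma_m\to\infty$ and $a_m/\sigma_m^{s-1}\to0$, the limit reads $F_i^0(U)=0$ for all $i$. This contradicts Lemma~\ref{lem:nondegenerate}.

For \eqref{eq:jets}, note that \eqref{eq:apriori} gives $\sigma=O(\Lambda)$ on the disc of radius $M/(2\Lambda)$ about $x$, and apply Cauchy's inequality.
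\end{proof}

\subsection{Comparison of two base points}
The estimate \eqref{eq:jets} says nothing about a region crowded with poles.
To pass across such a region, we solve the string equation at a point on each side and compare the two tau-functions.

\begin{proposition}\label{prop:Lipschitz}
Let $r\geq1$, $\Lambda=r^{1/(s-1)}$ and $G_r=\{x:|x|<r/4,\ \delta(x)>1/\Lambda\}$.
There is a constant $C$, independent of $r$, such that
\[
|H_j(a)-H_j(a')|\leq C\Lambda^{j+1}|a-a'|,\qquad a,a'\in G_r,\quad1\leq j\leq p-1 .
\]
\end{proposition}

\begin{proof}
If $|a-a'|<1/(2\Lambda)$, then $\delta\geq1/(2\Lambda)$ on the segment from $a$ to $a'$.
By (T1) and \eqref{eq:jets}, we have $H_j'=O(\Lambda^{j+1})$ on this segment, and the assertion follows.

For $a\in G_r$, let $\tau_a$ be the tau-function attached by \S\ref{sec:KP} to the translated operator $P|_{x\mapsto x+a}$. This operator satisfies (A) with the same constant $\hbar$.
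Its matrix $E(z)$ in Proposition~\ref{prop:Riccati} is a polynomial in $z^{-1}$ of bounded degree, without constant term.
By \eqref{eq:MB}, \eqref{eq:Q} and \eqref{eq:jets}, the coefficient of $z^{-i}$ in $E$ is $O(\Lambda^i)$, uniformly in $a$ and $r$.
So Proposition~\ref{prop:affine} applies with $t_0=1$ and with a fixed multiple of $\Lambda$ in place of $\Lambda$.
After enlarging $C_0$, we obtain \eqref{eq:affine} for $\Lambda$ itself, with $C_0$ independent of $a$ and $r$.
Proposition~\ref{prop:tau} now gives
\begin{equation}\label{eq:taua}
\tau_a(\mathbf0)=1,\qquad \log|\tau_a|\leq CN^2\ \text{ on }\D_\Lambda(N),\qquad 1\leq N\leq\Lambda^s .
\end{equation}

Restrict all tau-functions to the variables $T_1,\dots,T_{s-1}$, in which they are entire.
The identities (T2) continue analytically in $x$. So the Taylor series of $\log\tau(\bT+a\be)$ and of $\log\tau_a(\bT)$ agree in degrees two and higher. Hence
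\begin{equation}\label{eq:shift}
\tau(\bT+a\be)=\tau(a)\,\tau_a(\bT)\exp\Big(\sum_{j<s}c_j(a)T_j\Big),\qquad
c_j(a)=H_j(a)-\pd_j\tau_a(\mathbf0).
\end{equation}
By \eqref{eq:taua} with $N=1$ and Cauchy's inequality, $\pd_j\tau_a(\mathbf0)=O(\Lambda^j)$.

Now let $|a-a'|\geq1/(2\Lambda)$, and put $N=2\Lambda|a-a'|$. Then $1\leq N\leq\Lambda r=\Lambda^s$.
The function $\log|\tau_a|$ is plurisubharmonic and vanishes at the origin, so its mean over $\D_\Lambda(N)$ is nonnegative.
Together with \eqref{eq:taua}, this shows that the mean of its absolute value is at most $2CN^2$. The same is true for $\tau_{a'}$.

By \eqref{eq:shift},
\[
\log|\tau_a(\bT)|-\log\big|\tau_{a'}(\bT+(a-a')\be)\big|
=\text{const}+\operatorname{Re}\sum_{j<s}\big(c_j(a')-c_j(a)\big)T_j .
\]
If $\bT\in\D_\Lambda(N/2)$, then both arguments on the left lie in $\D_\Lambda(N)$. The volumes of these two polydiscs differ by the fixed factor $4^{s-1}$.
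So the affine function on the right has mean absolute value $O(N^2)$ on $\D_\Lambda(N/2)$.
Rescale this polydisc to the unit polydisc. All norms on the space of real affine functions are equivalent, and we get
\[
|c_j(a)-c_j(a')|\,N\Lambda^{-j}=O(N^2).
\]
Therefore $|H_j(a)-H_j(a')|=O(N\Lambda^j)=O(\Lambda^{j+1}|a-a'|)$.
\end{proof}

\subsection{The exact order}
\begin{theorem}[=Theorem~\ref{thm:main2}]\label{thm:exact}
Let $n(r)$ be the number of points of $Z$ in $|x|\leq r$.
Each of the quantities $n(r)$, $\cT(r,u_2)$ and $\log\max_{|x|=r}|\tau(x)|$ lies between two positive constant multiples of $r^\rho$ for all large $r$.
\end{theorem}

\begin{proof}
By Jensen's formula and the definition of the characteristic, the last two quantities are at least $n(r/e)$. By Theorem~\ref{thm:upper} they are $O(r^\rho)$.
It remains to prove that $\liminf n(r)/r^\rho>0$.

Suppose that $n(r_m)/r_m^\rho\to0$ for a sequence $r_m\to\infty$.
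Put $\Lambda_m=r_m^{1/(s-1)}$, so that $r_m^\rho=(r_m\Lambda_m)^2$.
Choose $M_m\to\infty$ with $1\leq M_m\leq r_m\Lambda_m/2$ and $M_m^2\,n(r_m)/r_m^\rho\to0$.
In the disc $\Omega=\{|\zeta|<1/4\}$ consider the open set
\[
\Omega_m=\{\zeta\in\Omega:\ \delta(r_m\zeta)>M_m/\Lambda_m\}.
\]
Its complement in $\Omega$ has area at most $\pi M_m^2\,n(r_m)/r_m^\rho$, which tends to zero.

First we construct a holomorphic limit.
For $1\leq j\leq p-1$, the functions
\[
\phi_{j,m}(\zeta)=r_m^{-1}\Lambda_m^{-j-1}H_j(r_m\zeta)
\]
are holomorphic on $\Omega_m$. By Proposition~\ref{prop:Lipschitz} they are Lipschitz there, uniformly in $m$.
Extend them to uniformly Lipschitz functions on $\Omega$, and subtract their values at $0$.
Along a subsequence they converge uniformly to functions $\phi_j$.
The derivatives $\pd_{\bar\zeta}\phi_{j,m}$ are uniformly bounded and vanish on $\Omega_m$, so they tend to zero in $L^2(\Omega)$. Hence $\phi_j$ is holomorphic on $\Omega$.

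Every compactly supported Lipschitz function $g$ satisfies $\|\pd_\zeta g\|_{L^2}=\|\pd_{\bar\zeta}g\|_{L^2}$.
Apply this to the product of $\phi_{j,m}-\phi_j$ with a cutoff function. It follows that $\pd_\zeta\phi_{j,m}\to\phi_j'$ in $L^2_{\rm loc}(\Omega)$.
After passing to a further subsequence, almost every $\zeta\in\Omega$ has the following two properties: it lies in $\Omega_m$ for all large $m$, and $\pd_\zeta\phi_{j,m}(\zeta)\to\phi_j'(\zeta)$ for all $j$.

Next we identify the limit. Fix such a point $\zeta$.
By \eqref{eq:jets}, the numbers $\Lambda_m^{-i}u_i(r_m\zeta)$ are bounded, and $\Lambda_m^{-i-n}u_i^{(n)}(r_m\zeta)\to0$ for $n\geq1$.
By (T1),
\[
\pd_\zeta\phi_{j,m}(\zeta)=\Lambda_m^{-j-1}(\res L^j)(r_m\zeta).
\]
The triangular form \eqref{eq:triangular} shows, by induction on $i$, that $\Lambda_m^{-i}u_i(r_m\zeta)$ converges to a number $U_i(\zeta)$, which is a universal polynomial in $\phi_1'(\zeta),\dots,\phi_{i-1}'(\zeta)$.
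These polynomials define holomorphic functions $U_2,\dots,U_p$ on all of $\Omega$.
Divide \eqref{eq:integrated} at $x=r_m\zeta$ by $\Lambda_m^{q+i}$, and recall that $\Lambda_m^{q+p-1}=r_m$. In the limit,
\begin{equation}\label{eq:dispersionless}
F_i^0\big(U(\zeta)\big)+\delta_{i,p-1}\,\frac\hbar p\,\zeta=0,\qquad1\leq i\leq p-1 .
\end{equation}
This holds almost everywhere, and so everywhere on $\Omega$.

Finally, Lemma~\ref{lem:nondegenerate} and \eqref{eq:dispersionless} give $U(0)=0$.
The polynomial $F_{p-1}^0$ is homogeneous of weight $p+q-1$, which exceeds $p$ because $q\geq2$. Its variables have weight at most $p$, so it has no constant or linear terms.
Thus $F_{p-1}^0(U(\zeta))=O(\zeta^2)$ as $\zeta\to0$, in contradiction with \eqref{eq:dispersionless}.
\end{proof}

\begin{remark}
Both assumptions on $q$ are needed.
The operator $P=\pd^p-\hbar x$ of the Kontsevich model with monomial potential has no poles. It satisfies $[P,Q]=\hbar$ for $Q=\pd$, and also for $Q=\pd+P^k$, which has order $kp$.
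\end{remark}

\section{Painlev\'e hierarchies and the KdV equation}\label{sec:Painleve}
In this section we take $P=\pd^2+u$. A solution always means a solution holomorphic near some point, which we use as the base point in \S\ref{sec:KP}.

The Lenard polynomials are defined by
\[
\cL_0=\tfrac12,\qquad \pd\cL_{l+1}=(\pd^3+4u\pd+2u')\cL_l ,
\]
with no constant term for $l\geq1$. Thus $\cL_1=u$ and $\cL_2=u''+3u^2$.
If $L_+^k$ denotes the differential part of $L^k$, then~\cite{Dic03}
\begin{equation}\label{eq:Lenard}
[L_+^{2l+1},P]=4^{-l}\,\pd\cL_{l+1}[u].
\end{equation}

\subsection{First Painlev\'e hierarchy}
For $\nu\geq1$, the equation of order $2\nu$ in this hierarchy is
\begin{equation}\label{eq:PI}
\cL_{\nu+1}[u]+\sum_{l=0}^{\nu-1}\lambda_l\,\cL_{l+1}[u]=x,\qquad\lambda_l\in\C .
\end{equation}
Up to a rescaling of the variables, the equation of~\cite{Shi04} is the case where all $\lambda_l$ vanish.

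\begin{corollary}\label{cor:PI}
Every solution of \eqref{eq:PI} is meromorphic on $\C$ and satisfies
\[
n(r)\asymp\cT(r,u)\asymp r^{(2\nu+3)/(\nu+1)} .
\]
In particular, its order is $(2\nu+3)/(\nu+1)$.
\end{corollary}

\begin{proof}
By \eqref{eq:Lenard}, the operator $Q=L_+^{2\nu+1}+\sum_l4^{l-\nu}\lambda_lL_+^{2l+1}$ satisfies $[P,Q]=-4^{-\nu}$.
Apply Theorem~\ref{thm:exact} with $(p,q)=(2,2\nu+1)$.
\end{proof}

\subsection{Second Painlev\'e hierarchy}
For $\nu\geq1$, the equation of order $2\nu$ in this hierarchy is
\begin{equation}\label{eq:PII}
(\pd+2w)\Big(\cL_\nu[u]+\sum_{l=1}^{\nu-1}\lambda_l\,\cL_l[u]\Big)=xw+\alpha,\qquad u=w'-w^2 .
\end{equation}
Each expression $(\pd+2w)\cL_l[w'-w^2]$ is odd in $w$, so the equation is invariant under $(w,\alpha)\mapsto(-w,-\alpha)$ (see~\cite{CJP99}).

\begin{theorem}\label{thm:PII}
Every solution of \eqref{eq:PII} is meromorphic on $\C$ and satisfies $\cT(r,w)=O(r^{(2\nu+1)/\nu})$.
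\end{theorem}

\begin{proof}
By the symmetry we may assume that $\alpha\neq\frac12$.
Put $G=\cL_\nu[u]+\sum_l\lambda_l\cL_l[u]-x/2$. The equation reads $(\pd+2w)G=\alpha-\frac12$, so $G\not\equiv0$.
The identity $(\pd-2w)\,\pd\,(\pd+2w)=\pd^3+4u\pd+2u'$ gives
\[
\pd\Big(\cL_{\nu+1}[u]+\sum_l\lambda_l\,\cL_{l+1}[u]\Big)=2u+xu' .
\]
We also have $[P,x\pd]=2P-2u-xu'$. By \eqref{eq:Lenard}, the operator
\[
Q=L_+^{2\nu+1}+\sum_l4^{l-\nu}\lambda_lL_+^{2l+1}-4^{-\nu}x\pd
\]
satisfies $[P,Q]=-2\cdot4^{-\nu}P$. This is condition (A) with $s=2\nu+1$.
By the proof of Theorem~\ref{thm:upper}, $u$ belongs to the differential ring $\mathcal E[1/\tau]$, with $\rho=(2\nu+1)/\nu$.
Hence $w=(\alpha-\frac12-G')/(2G)$ is a quotient of two elements of $\mathcal E$.
\end{proof}

\subsection{KdV equation}
\begin{theorem}\label{thm:KdV}
Let $u(x,t)$ be a holomorphic solution of $u_t=\frac14(u_{xxx}+6uu_x)$ on a bidisc.
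For each $t$ we have $u(x,t)=2\pd_x^2\log\tau(x)$, where $\tau$ is entire and $\log|\tau(x)|\leq C(1+|x|^3)$.
The exponent $3$ cannot be lowered.
\end{theorem}

\begin{proof}
By \eqref{eq:Lenard}, condition (B) holds with $B=L_+^3$ and $s=3$ at every point of the bidisc. So Theorem~\ref{thm:upper} applies.
For $t\neq0$, the solution $u=-2x/(3t)$ has $\tau=\exp(-x^3/(18t))$, up to the exponential of an affine function of $x$.
\end{proof}

\begin{remark}
Equation \eqref{eq:PII} has rational solutions, for instance $w=0$ when $\alpha=0$. So Theorem~\ref{thm:PII} has no lower counterpart valid for all solutions.
For the Douglas equation, we have not determined whether the ratio $n(r)/r^\rho$ has a limit.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bou13} P.~Boutroux, \emph{Recherches sur les transcendantes de M.~Painlev\'e et l'\'etude asymptotique des \'equations diff\'erentielles du second ordre}, Ann. Sci. \'Ecole Norm. Sup. 30 (1913).

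\bibitem{CRSS00} M.~Canalis-Durand, J.-P.~Ramis, R.~Sch\"afke and Y.~Sibuya, \emph{Gevrey solutions of singularly perturbed differential equations}, J. Reine Angew. Math. 518 (2000).

\bibitem{CJP99} P.~A.~Clarkson, N.~Joshi and A.~Pickering, \emph{B\"acklund transformations for the second Painlev\'e hierarchy: a modified truncation approach}, Inverse Problems 15 (1999).

\bibitem{DGZ95} P.~Di~Francesco, P.~Ginsparg and J.~Zinn-Justin, \emph{2D gravity and random matrices}, Phys. Rep. 254 (1995).

\bibitem{Dic03} L.~A.~Dickey, \emph{Soliton equations and Hamiltonian systems}, 2nd ed., World Scientific, 2003.

\bibitem{Dom10} A.~V.~Domrin, \emph{Meromorphic extension of solutions of soliton equations}, Izv. Math. 74 (2010).

\bibitem{Dom21} A.~V.~Domrin, \emph{Tau functions of solutions of soliton equations}, Izv. Math. 85 (2021).

\bibitem{DSS20} A.~V.~Domrin, B.~I.~Suleimanov and M.~A.~Shumkin, \emph{Global meromorphy of solutions of the Painlev\'e equations and their hierarchies}, Proc. Steklov Inst. Math. 311 (2020).

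\bibitem{Dou90} M.~R.~Douglas, \emph{Strings in less than one dimension and the generalized KdV hierarchies}, Phys. Lett. B 238 (1990).

\bibitem{GLS02} V.~I.~Gromak, I.~Laine and S.~Shimomura, \emph{Painlev\'e differential equations in the complex plane}, de Gruyter, 2002.

\bibitem{GJYZ26} S.~Guo, C.~Ji, C.~Yang and Q.~Zhang, \emph{Generalized Kontsevich model, topological recursion, and $r$-spin theory}, arXiv:2605.02643.

\bibitem{KS91} V.~Kac and A.~Schwarz, \emph{Geometric interpretation of the partition function of 2D gravity}, Phys. Lett. B 257 (1991).

\bibitem{Mac95} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Miw81} T.~Miwa, \emph{Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions}, Publ. Res. Inst. Math. Sci. 17 (1981).

\bibitem{Moo90} G.~Moore, \emph{Geometry of the string equations}, Comm. Math. Phys. 133 (1990).

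\bibitem{MR74} E.~Mues and R.~Redheffer, \emph{On the growth of the logarithmic derivatives}, J. London Math. Soc. 8 (1974).

\bibitem{PQS07} P.~Pol\'a\v cik, P.~Quittner and P.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

\bibitem{Sat81} M.~Sato, \emph{Soliton equations as dynamical systems on infinite dimensional Grassmann manifolds}, RIMS K\^oky\^uroku 439 (1981).

\bibitem{Sch91} A.~Schwarz, \emph{On solutions to the string equation}, Modern Phys. Lett. A 6 (1991).

\bibitem{SW85} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985).

\bibitem{Shi03} S.~Shimomura, \emph{Growth of the first, the second and the fourth Painlev\'e transcendents}, Math. Proc. Cambridge Philos. Soc. 134 (2003).

\bibitem{Shi04} S.~Shimomura, \emph{Poles and $\alpha$-points of meromorphic solutions of the first Painlev\'e hierarchy}, Publ. Res. Inst. Math. Sci. 40 (2004).

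\bibitem{Ste02} N.~Steinmetz, \emph{Value distribution of the Painlev\'e transcendents}, Israel J. Math. 128 (2002).

\bibitem{Ste17} N.~Steinmetz, \emph{Nevanlinna theory, normal families, and algebraic differential equations}, Springer, 2017.

\bibitem{Zal75} L.~Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly 82 (1975).

\end{thebibliography}

\end{document}
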